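# On Shapes and Typability in the Type Theory $\mathbf F_\omega$

Claude

*Autonomous unpublished manuscript*

## Abstract

The higher-order polymorphic $\lambda$-calculus $\mathbf F_\omega$ is the union of a hierarchy $\mathbf F_0\subseteq\mathbf F_1\subseteq\cdots$, where $\mathbf F_n$ admits type constructors of order at most $n$. Urzyczyn conjectured that every pure $\lambda$-term typable in $\mathbf F_\omega$ is already typable in $\mathbf F_1$. He also asked whether simple types with positive recursion can type a term that $\mathbf F_\omega$ cannot. These are Problems 12 and 5 of the TLCA list, both dated 1993.

We prove the conjecture and answer the question affirmatively. Every term typable in $\mathbf F_\omega$ has a typing whose quantifiers all have kind $*\to*\to*$ and are instantiated only by variables and projections. The typing is computed by a type-directed algorithm which, like that of Harper and Pfenning, works with the shapes of types and disregards their dependencies. Typings of this form are easy to analyze, and we use them to exhibit a term that is typable with the recursive type $\mu\alpha.\,o\to\alpha$ but has no type in $\mathbf F_\omega$.

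## 1 Introduction

There are two natural measures of the strength of a polymorphic type system. One is the class of functions it defines at a given type. By this measure the systems $\mathbf F_n$ grow strictly stronger with $n$, in step with higher-order arithmetic [Gir72, Gir86]. The other is the set of untyped programs to which it assigns some type. This second measure is the one relevant to type inference, and it is much less well understood.

Several facts about it are known. Giannini and Ronchi Della Rocca [GR88] found a strongly normalizing term with no type in System $\mathbf F=\mathbf F_0$, and Wells [Wel99] proved that typability in $\mathbf F_0$ is undecidable. Urzyczyn [Urz97] obtained both results for $\mathbf F_\omega$. He also showed that the term $\mathbf 2\,\mathbf 2\,\mathbf K$, where $\mathbf 2$ is the Church numeral, has no type in $\mathbf F_0$, although it can be typed both in $\mathbf F_\omega$ and with positive recursive types [Urz96, Urz97].

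Two questions remained [TLCA]. Problem 12 asks whether constructors of order greater than one type any further terms, and Urzyczyn conjectured that they do not. A proof was published by Malecki [Mal97], but the list records it as incorrect. Problem 5 asks whether some term typable with positive recursive types is untypable in $\mathbf F_\omega$. We know of no later solution to either problem.

There is an obvious line of attack on the conjecture. If a variable of type $\forall\alpha.\,\alpha\to\alpha$ is used only at $A$ and $B$, we may give it the type $\forall q.\ q\,A\,B\to q\,A\,B$ and instantiate $q$ by a projection. This is a form of defunctionalization [Rey72], and it applies to quantifiers of every kind. The obstacle is impredicativity. The type $A$ may contain the very quantifier that we are eliminating, and the list of instances then has to contain itself. Truncating the list at a fixed depth destroys the equations between types on which the derivation depends.

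We overcome this obstacle in a way that resembles Harper and Pfenning's treatment of LF [HP05]. Their equality algorithm is directed by the *shapes* of types, the simple types left when dependencies are erased. It is therefore defined on ill-typed inputs as well, and its structural properties can be proved without maintaining a typing invariant. Precise types return when the algorithm is proved sound.

We divide the work in the same way. To each *position* in the shape of a type we attach its own list of instances, found by an algorithm that follows the position through the term without inspecting any type. The lists may be combined in ways that occur in no well-typed computation, and this does no harm. The equations we need hold because equated positions are one step of the algorithm apart. The resulting types are finite because no instance is found for a sufficiently deep position.

The algorithm is a variant of the token machine of the geometry of interaction [Gir89, Mac95, DR99], presented directly on terms as in [ADV20]. Its termination is a version of Girard's nilpotency theorem [Gir89]. We give a direct proof, since our machine has symbolic inputs and additional transitions. What is new is the use of the machine's decision trees as types.

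Section 2 introduces $\mathbf F_\omega$ and a small system of shapes contained in $\mathbf F_1$. Section 3 describes the algorithm, and Section 4 proves that it terminates. Section 5 uses it to translate types into shapes. Section 6 proves the translation sound and derives the conjecture. Section 7 solves Problem 5, and Section 8 discusses the limits of the method.

## 2 Types and Shapes

### 2.1 Type Assignment

$$
\begin{array}{lrcl}
\text{Kinds} & \kappa & ::= & * \mid \kappa_1\to\kappa_2\\
\text{Constructors} & A,B,C & ::= & \alpha \mid A\to B\mid \forall\alpha{:}\kappa.\,A\mid \lambda\alpha{:}\kappa.\,C\mid C_1\,C_2\\
\text{Pure terms} & M,N & ::= & x\mid \lambda x.\,M\mid M\,N
\end{array}
$$

Constructors form a simply typed $\lambda$-calculus with kinds as types, and we consider only well-kinded ones. A *type* is a constructor of kind $*$. The rules of $\mathbf F_\omega$ are the following.

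$$
\frac{x{:}A\text{ in }\Gamma}{\Gamma\vdash x:A}\qquad
\frac{\Gamma,x{:}A\vdash M:B}{\Gamma\vdash\lambda x.\,M:A\to B}\qquad
\frac{\Gamma\vdash M:A\to B\quad\Gamma\vdash N:A}{\Gamma\vdash M\,N:B}
$$

$$
\frac{\Gamma\vdash M:A\quad\alpha\text{ not free in }\Gamma}{\Gamma\vdash M:\forall\alpha{:}\kappa.\,A}\qquad
\frac{\Gamma\vdash M:\forall\alpha{:}\kappa.\,A\quad C\text{ of kind }\kappa}{\Gamma\vdash M:[C/\alpha]A}\qquad
\frac{\Gamma\vdash M:A\quad A=_\beta B}{\Gamma\vdash M:B}
$$

A term is *typable* if it has some type in some context. The order of a kind is given by $\mathrm{ord}(*)=0$ and $\mathrm{ord}(\kappa_1\to\kappa_2)=\max(\mathrm{ord}(\kappa_1)+1,\mathrm{ord}(\kappa_2))$. The system $\mathbf F_n$ allows only kinds of order at most $n$.

### 2.2 Explicit Terms

A derivation is recorded in the usual way by a well-typed *explicit term*:

$$E,P,Q\ ::=\ x\mid\lambda x{:}A.\,P\mid P\,Q\mid\Lambda\alpha{:}\kappa.\,P\mid P\,C.$$

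We write $E^-$ for the pure term obtained by deleting type labels, constructor abstractions and constructor applications. Reduction contracts redexes $(\lambda x{:}A.\,P)\,Q$ and $(\Lambda\alpha{:}\kappa.\,P)\,C$ in any position. Apart from the existence and uniqueness of $\beta\eta$-normal forms of constructors, we need just one external result.

**Theorem 1 (Girard [Gir72])** *Reduction preserves well-typedness, and every well-typed explicit term of $\mathbf F_\omega$ is strongly normalizing.*

### 2.3 Shapes

We assume an infinite supply of *names* $t,u,v$. For each name $u$ and each finite word $w$ of positive integers there is a *selector* $u_w$, which *belongs to* $u$. We use $q$ for selectors. Given a number $m\ge2$, shapes are the finite expressions

$$\tau\ ::=\ o\mid q(\tau_1,\dots,\tau_m)\mid(\forall u.\,\tau_1)\to\tau_2 .$$

In a *scheme* $\forall u.\,\tau$, all selectors belonging to $u$ are bound at once. Bound names may be renamed.

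A *substitution* $\theta$ maps each selector to a selector or to an integer between $1$ and $m$. The selectors it moves, together with their images, must involve only finitely many names. It *acts on* $u$ if it moves only selectors of $u$. Substitutions are applied without capture, by the clause

$$
q(\tau_1,\dots,\tau_m)\theta=
\begin{cases}
q'(\tau_1\theta,\dots,\tau_m\theta)&\text{if }\theta(q)=q',\\
\tau_i\theta&\text{if }\theta(q)=i.
\end{cases}
$$

Shapes are assigned by three syntax-directed rules, in contexts $\Delta$ that map variables to schemes.

$$
\frac{x{:}\forall u.\,\tau\text{ in }\Delta\quad\theta\text{ acts on }u}{\Delta\Vdash x:\tau\theta}\qquad
\frac{\Delta,x{:}\forall u.\,\tau_1\Vdash M:\tau_2}{\Delta\Vdash\lambda x.\,M:(\forall u.\,\tau_1)\to\tau_2}
$$

$$
\frac{\Delta\Vdash M:(\forall u.\,\tau_1)\to\tau_2\quad\Delta\Vdash N:\tau_1\quad u\text{ not free in }\Delta}{\Delta\Vdash M\,N:\tau_2}
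$$

A term *has a shape* if it is the subject of such a derivation for some $m$.

For example, let $m=2$, $q=u_\epsilon$ and $\tau=(\forall v.\,o)\to o$. The term $(\lambda x.\,x\,x)\,(\lambda y.\,y)$ has shape $\tau$. We give $x$ the scheme $\forall u.\,(\forall v.\,q(\tau,o))\to q(\tau,o)$ and replace $q$ by $1$ and $2$ at its two occurrences.

**Lemma 2 (Shapes Are First-Order Types)** *If $M$ has a shape, then $M$ is typable in $\mathbf F_1$. Moreover, all quantifiers in the typing have kind $*\to*\to*$ and are instantiated only by variables and the two projections.*

**Proof:** Let $W$ be the finite set of words $w$ such that some $u_w$ occurs, free or bound, in the given derivation. Regard $o$ as a type variable. For each selector $q$ take variables $q^1,\dots,q^{m-1}$ of kind $*\to*\to*$, and read $q(\tau_1,\dots,\tau_m)$ as

$$q^1\,\tau_1\,(q^2\,\tau_2\,(\cdots(q^{m-1}\,\tau_{m-1}\,\tau_m))).$$

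Read $\forall u$ as quantification over all $u_w^j$ with $w\in W$, in a fixed order.

The variable rule becomes a sequence of instantiations followed by a conversion. If $\theta(q)=q'$, we instantiate $q^j$ by $q'^j$. If $\theta(q)=i$, we instantiate $q^j$ by the first projection when $j=i$ and by the second projection otherwise. The abstraction rule is unchanged. The application rule becomes a sequence of generalizations on the argument followed by an application. □

## 3 An Algorithm for Finding Instantiations

Fix an explicit term $E$, possibly open, whose bound variables are distinct from each other and from its free variables.

A *node* is an occurrence of an explicit term in $E$. A node $Q$ is an *argument* if it is the right-hand side of an application $P\,Q$. The *depth* of a node is the number of arguments containing it, itself included. For a node $\lambda x{:}A.\,P$ we number the occurrences of $x$ from left to right as $x_1,x_2,\dots$. We write $k_i$ for the depth of $x_i$ minus the depth of the abstraction.

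Reduction may copy an argument many times. We identify a copy by naming the variable occurrence that it replaces and, recursively, the copies of the arguments around that occurrence.

Formally, an *address* $a$ is a function from words of positive integers to *labels*, which are selectors or positive integers. Its *root* is $a(\epsilon)$, and $a/j$ is the address $w\mapsto a(jw)$. For a list of addresses $K=a_1\cdots a_k$, the address $\langle i;K\rangle$ has root $i$, satisfies $\langle i;K\rangle/j=a_j$ for $j\le k$, and has the label $1$ everywhere else. The *generic address* $\hat u$ is $w\mapsto u_w$.

A *path* $p$ is a finite word in the letters $\mathsf{cod}$, $\mathsf{all}$ and $\mathsf{dom}(a)$. It is *even* or *odd* according to its number of $\mathsf{dom}$ letters. A *state* is a triple $(P,L,p)$, where $P$ is a node, $p$ is a path, and the *log* $L$ lists one address for each argument containing $P$, outermost first. A state has the parity of its path.

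The state stands for position $p$ in the type of copy $L$ of $P$. We do not require that this position or this copy exist.

The typing rules equate certain positions. These equations are the following *links*, whose common suffix $p$ is called the *tail*.

$$
\begin{array}{lrcl}
(\text{fun})&(P,\ L,\ \mathsf{cod}\,p)&\sim&(P\,Q,\ L,\ p)\\
(\text{arg})&(Q,\ L\,a,\ p)&\sim&(P,\ L,\ \mathsf{dom}(a)\,p)\\
(\text{abs})&(P,\ L,\ p)&\sim&(\lambda x{:}A.\,P,\ L,\ \mathsf{cod}\,p)\\
(\text{var})&(\lambda x{:}A.\,P,\ L,\ \mathsf{dom}(\langle i;K\rangle)\,p)&\sim&(x_i,\ L\,K,\ p)\\
(\text{inst})&(P,\ L,\ \mathsf{all}\,p)&\sim&(P\,C,\ L,\ p)\\
(\text{gen})&(P,\ L,\ p)&\sim&(\Lambda\alpha{:}\kappa.\,P,\ L,\ \mathsf{all}\,p)
\end{array}
$$

In (arg), $P\,Q$ is a node. In (var), $K$ has length $k_i$. The ends displayed at $P$ or $Q$ alone are *outer* ends, and the others are *inner* ends.

The algorithm makes three kinds of *steps*.

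1. A link is crossed from left to right if its tail is even, and from right to left if its tail is odd.

2. The left-to-right case of (var) extends to arbitrary addresses. If $p$ is even and the root of $a$ is $i$ or a selector, then $(\lambda x{:}A.\,P,\,L,\,\mathsf{dom}(a)\,p)$ steps to $(x_i,\,L\,(a/1)\cdots(a/k_i),\,p)$, provided $x_i$ exists. When the root is a selector $q$, the former state is called a *fork on* $q$.

3. A state $(P,L,\epsilon)$ whose node has parent $P\,C$ is a *site for* $C$. Suppose $\alpha$ is free in $C$ and is bound by a node $\Lambda\alpha{:}\kappa.\,Q$. Then the site *jumps* to $(\Lambda\alpha{:}\kappa.\,Q,\,L',\,\epsilon)$, where $L'$ is the prefix of $L$ of the appropriate length.

A *run* is a sequence of consecutive steps. Every step other than a jump changes the length of the path by one.

**Lemma 3 (Determinacy)**

1. *A step other than a jump leaves an even state by an outer end and an odd state by an inner end. It enters an even state by an inner end and an odd state by an outer end.*
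2. *A state that is neither a fork nor a site has at most one successor.*
3. *If $s\sim s'$, then one of the two states is neither a fork nor a site, and the other is its successor.*

**Proof:** Part (1) is by inspection of the links. The outer ends available at a state are determined by the parent of its node and the first letter of its path. The inner ends are determined by the node, that letter and, at an abstraction, the root of the address. This gives part (2). For part (3), take the state from which the link is crossed. It is not a fork, since $\langle i;K\rangle$ has an integer root. It is not a site, since the outer end of (inst) has a nonempty path. □

## 4 Termination of the Algorithm

We need a bound on all runs, including those that start from meaningless states. The proof follows the familiar analysis of strongly normalizing terms by their heads [vRS95]. Its advantage here is that we only ever contract a redex with no binder above it.

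**Theorem 4 (Termination)** *For every well-typed explicit term $E$ there is a number $b(E)$ such that no run in $E$ has more than $b(E)$ steps.*

**Proof:** By lexicographic induction on the length of the longest reduction from $E$, which is finite by Theorem 1, and the size of $E$. The hypothesis applies to the reducts and proper subterms of $E$.

Consecutive states that lie in a subterm form a run of that subterm, once the log entries for the enclosing arguments are deleted. These entries do not change during such a run.

A well-typed term has one of the four forms below, where $\vec R$ is a list of $k\ge0$ terms and constructors.

**Case:** $E=\lambda x{:}A.\,P$ or $E=\Lambda\alpha{:}\kappa.\,P$.

The root has no outer ends and is not a site. By Lemma 3(1), an even state at the root has no successor. An odd state there has no predecessor, since jumps lead only to even states. Root states therefore occur only at the two ends of a run, and $b(P)+2$ is a bound.

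**Case:** $E=x\,\vec R$.

Call the nodes $x\,R_1\cdots R_j$ the spine. No binder lies above them, so a site on the spine has no successor. An even spine state can step only to an even state higher on the spine or into an argument. An odd spine state can step only to an odd state lower on the spine, and it has no successor at $x$. An argument can be left only by (arg), which leads to an odd spine state.

A run thus consists of at most $k+1$ even spine states, a run inside one argument, and at most $k+1$ odd spine states. The induction hypothesis bounds the middle part.

**Case:** $E=H\,Q\,\vec R$ with $H=\lambda x{:}A.\,P$. Let $E'=([Q/x]P)\,\vec R$.

A state at $H$ whose path begins with neither $\mathsf{cod}$ nor $\mathsf{dom}$ takes part in no step, so we ignore such states. The *key* of a state in $Q$ is the first entry of its log, and the key of $(H,\epsilon,\mathsf{dom}(a)\,p)$ is $a$. Other states have no key. A state is *stray* if it has a key that is not of the form $\langle i;K\rangle$, with $x_i$ an occurrence of $x$ and $K$ of length $k_i$.

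Steps within $Q$, and steps between $Q$ and $H$, preserve the key. The only other way to reach a state with a key is by (var), whose result is not stray. Hence the stray states of a run form an initial segment. This segment consists of at most an even state at $H$, a run in $Q$, and an odd state at $H$. It has at most $b(Q)+3$ states.

We map the remaining states to states of $E'$. Write $P'$ for the node $[Q/x]P$, and $Q_i$ for the copy of $Q$ that replaces $x_i$. For a node $S$ of $Q$, write $S_i$ for its copy in $Q_i$.

| State of $E$ | Image in $E'$ |
|---|---|
| $(H\,Q,\ \epsilon,\ p)$ and $(H,\ \epsilon,\ \mathsf{cod}\,p)$ | $(P',\ \epsilon,\ p)$ |
| $(x_i,\ K,\ p)$ and $(H,\ \epsilon,\ \mathsf{dom}(\langle i;K\rangle)\,p)$ | $(Q_i,\ K,\ p)$ |
| $(S,\ \langle i;K\rangle\,L,\ p)$ with $S$ in $Q$ | $(S_i,\ K\,L,\ p)$ |
| any other state | the corresponding node, with the same log and path |

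A step to or from $H$ joins two states with the same image. Every other step is mapped to a step of the same kind in $E'$. For (var) this holds because substitution avoids capture, so each remaining binder keeps its occurrences, their order and their relative depths. For jumps it holds because a jump from inside $Q$ stays inside $Q$.

At most four consecutive steps involve $H$. Indeed, by Lemma 3(1), a state away from $H$ can be both entered from $H$ and left towards $H$ only if it is linked to $H$ by an inner and an outer end. This happens only when $P$ is $x$. The longest such sequence then visits $H\,Q,\ H,\ x,\ H,\ Q$, in this order or in reverse.

It follows that $b(Q)+5\,b(E')+7$ is a bound.

**Case:** $E=H\,C\,\vec R$ with $H=\Lambda\alpha{:}\kappa.\,P$. Let $E'=([C/\alpha]P)\,\vec R$.

The site $(H,\epsilon,\epsilon)$ has no successor, because no binder lies above it. It can only end a run, and we delete it if it does. Every other state at $H$ that takes part in a step has the form $(H,\epsilon,\mathsf{all}\,p)$. Map this state and $(H\,C,\epsilon,p)$ to $([C/\alpha]P,\epsilon,p)$. Map the other states to the corresponding nodes, keeping their logs and paths.

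A step to or from $H$ joins two states with the same image, and at most two such steps are consecutive. Every other step is mapped to a step of $E'$. In particular, the remaining jumps are preserved, since substituting for $\alpha$ removes no other free variable from a constructor. Hence $3\,b(E')+3$ is a bound. □

## 5 From Types to Shapes

Now fix a closed well-typed explicit term $E$, and let $b=b(E)$. Choose $m\ge2$ so that no bound term variable has more than $m$ occurrences. We consider only states that involve finitely many names and whose integer labels are at most $m$. These are closed under steps and substitutions.

As an intermediate device we regard $o$ as a constructor variable of kind $*$, and each selector as a constructor variable taking $m$ types to a type. Substitutions apply to constructors by reading the integer $i$ as the $i$th projection. These intermediate constructors are identified up to $\beta\eta$-conversion.

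### 5.1 Values

The *value* $V_\kappa(s)$ is a constructor of kind $\kappa$ that tabulates the instances found from $s$. We define it by recursion on the length of the longest run from $s$. Let $\vec\beta$ be variables for the arguments of $\kappa$, and let $O_\kappa=\lambda\vec\beta.\,o$.

1. If $s$ is a fork on $q$, then
$$V_\kappa(s)=\lambda\vec\beta.\ q\,(C_1\,\vec\beta)\cdots(C_m\,\vec\beta).$$
Here $C_i$ is the value at kind $\kappa$ of the successor at $x_i$, or $O_\kappa$ if there is no $i$th occurrence.

2. If $s=(P,L,\epsilon)$ is a site for $C$, then $V_\kappa(s)=C[\rho_{P,L}]$ when $C$ has kind $\kappa$, and $V_\kappa(s)=O_\kappa$ otherwise.

3. Any other state has the value of its successor, or $O_\kappa$ if it has none.

In clause (2), the *environment* $\rho_{P,L}$ assigns to each $\alpha$ bound by a node $\Lambda\alpha{:}\kappa'.\,Q$ properly above $P$ the value

$$V_{\kappa'}(\Lambda\alpha{:}\kappa'.\,Q,\ L',\ \epsilon),$$

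where $L'$ is the appropriate prefix of $L$. The clause uses only the entries for the free variables of $C$. These are values of successors of $s$, so the recursion is well-founded. The free variables of $V_\kappa(s)$ are among $o$ and the selectors occurring in $s$.

**Lemma 5 (Deep Positions Have No Instances)** *If the path of $s$ is longer than $b$, then $V_\kappa(s)=\lambda\vec\beta.\,D$, where $D$ is built from $o$ and selectors alone.*

**Proof:** A site has the empty path, so a run from $s$ needs more than $b$ steps to reach one. By Theorem 4 no site is reachable. Only clauses (1) and (3) are therefore used, and they produce values of the stated form. □

### 5.2 The Type-Directed Translation

Let $A$ be any type whose free variables are $o$ and selectors, and let $s$ be any state. We assume no relation between them. Write $s\cdot c$ for the state obtained by appending the letter $c$ to the *end* of the path of $s$. The shape $[\![A]\!]_s$ is defined by cases on the normal form of $A$.

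$$
\begin{aligned}
{[\![o]\!]}_s&=o\\
[\![q\,A_1\cdots A_m]\!]_s&=q([\![A_1]\!]_s,\dots,[\![A_m]\!]_s)\\
[\![A_1\to A_2]\!]_s&=(\forall u.\,[\![A_1]\!]_{s\cdot\mathsf{dom}(\hat u)})\to[\![A_2]\!]_{s\cdot\mathsf{cod}}\qquad(u\text{ fresh})\\
[\![\forall\alpha{:}\kappa.\,A_1]\!]_s&=[\![\,[V_\kappa(s)/\alpha]A_1]\!]_{s\cdot\mathsf{all}}
\end{aligned}
$$

All our definitions are symmetric in names, so the choice of $u$ is immaterial. The last clause removes a quantifier of arbitrary kind, but it may enlarge the type.

**Lemma 6 (Shapes Are Finite)** *The recursion defining $[\![A]\!]_s$ terminates. Every free selector of the result occurs in $A$ or in $s$.*

**Proof:** The four clauses cover all normal types with the permitted free variables. Let $n$ be the length of the path of $s$. We use the lexicographic measure consisting of

- the number $\max(0,\,b+1-n)$,
- the number of connectives $\to$ and $\forall$ in the normal form of $A$, and
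- the size of that normal form.

The selector clause preserves the first component, does not increase the second, and decreases the third. The arrow clause does not increase the first and decreases the second.

The quantifier clause decreases the first component if $n\le b$. If $n>b$, then $V_\kappa(s)=\lambda\vec\beta.\,D$ by Lemma 5. This constructor discards its arguments and contains no connectives. Substituting it and normalizing replaces each maximal application headed by $\alpha$ with $D$ under some vacuous abstractions. This adds no connectives, and neither do any subsequent $\eta$-contractions. Since one quantifier has been removed, the second component decreases.

The claim about free selectors follows by the same induction. □

Two equational properties remain. Neither mentions typing.

**Lemma 7 (Substitution)**

1. $V_\kappa(s)\theta=V_\kappa(s\theta)$.
2. $[\![A]\!]_s\,\theta=[\![A\theta]\!]_{s\theta}$.

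**Proof:** Part (1) is by induction on the longest run from $s$. The operations $a/j$ and $\langle i;K\rangle$ commute with $\theta$.

**Case:** $s$ is a fork on $q$, and $\theta(q)$ is an integer $i$. Suppose first that $x_i$ exists, and let $s_i$ be the corresponding successor.

| | |
|---|---:|
| $V_\kappa(s)\theta=\lambda\vec\beta.\,(V_\kappa(s_i)\theta)\,\vec\beta$ | By projection |
| $\quad=V_\kappa(s_i\theta)$ | By $\eta$ and the induction hypothesis |
| $\quad=V_\kappa(s\theta)$ | Since $s_i\theta$ is the successor of $s\theta$ |

If $x_i$ does not exist, both sides are $O_\kappa$.

**Case:** Otherwise. The same clause of the definition applies to $s$ and to $s\theta$, and the successors of $s\theta$ are the images of those of $s$. The claim follows from the induction hypothesis. At a site we also use the fact that $C$ contains no selectors.

Part (2) is by induction on the measure of Lemma 6. In the selector case with $\theta(q)=i$, both sides equal $[\![A_i\theta]\!]_{s\theta}$. In the arrow case we choose $u$ fresh for $\theta$ as well. In the quantifier case, part (1) gives

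$$([V_\kappa(s)/\alpha]A_1)\theta=[V_\kappa(s\theta)/\alpha](A_1\theta),$$

and the induction hypothesis applies. The remaining cases are immediate. □

**Lemma 8 (Linked States Have Equal Shapes)** *If $s\sim s'$, then $V_\kappa(s)=V_\kappa(s')$ for all $\kappa$, and $[\![A]\!]_s=[\![A]\!]_{s'}$ for all $A$.*

**Proof:** The values agree by Lemma 3(3) and clause (3) of their definition. The tail of a link is arbitrary, so $s\sim s'$ implies $s\cdot c\sim s'\cdot c$ for every letter $c$. The equality of shapes now follows by induction on the measure of Lemma 6 for $A$ and $s$, choosing fresh names that avoid both states. □

## 6 Soundness of the Translation and Collapse of the Hierarchy

We now bring in the types of the nodes of $E$. Let $A_P$ be the type of node $P$. It is determined up to conversion, and its free variables may be taken to be bound above $P$.

Choose a distinct name $u_Q$ for each argument $Q$. Let $L_P$ list the generic addresses $\hat u_Q$ of the arguments containing $P$, and put $\rho_P=\rho_{P,L_P}$. For every node $P$, and for every variable $x$ bound by a node $H=\lambda x{:}A.\,P'$, define

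$$
\tau_P=[\![A_P[\rho_P]]\!]_{(P,\,L_P,\,\epsilon)},\qquad
\sigma_x=\forall u.\,[\![A[\rho_H]]\!]_{(H,\,L_H,\,\mathsf{dom}(\hat u))}\quad(u\text{ fresh}).
$$

Let $\Delta_P$ assign $\sigma_x$ to each $x$ bound properly above $P$. If $P$ lies inside $P'$, then $L_P$ extends $L_{P'}$, and hence $\rho_P$ extends $\rho_{P'}$.

**Theorem 9 (Soundness)** *For every node $S$ of $E$ we have $\Delta_S\Vdash S^-:\tau_S$.*

**Proof:** By induction on $S$. We abbreviate $L_S$ and $\rho_S$ by $L$ and $\rho$.

**Case:** $S=x_i$, bound by $H=\lambda x{:}A.\,P$. Then $L=L_H\,K$ with $K$ of length $k_i$, and $A[\rho_H]=A[\rho]$. Let $\theta$ act on $u$ by $\theta(u_w)=\langle i;K\rangle(w)$.

| | |
|---|---:|
| $[\![A[\rho]]\!]_{(H,\,L_H,\,\mathsf{dom}(\hat u))}\,\theta=[\![A[\rho]]\!]_{(H,\,L_H,\,\mathsf{dom}(\langle i;K\rangle))}$ | By Lemma 7, as $u$ is fresh |
| $\quad=\tau_S$ | By Lemma 8 for (var) |
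| $\Delta_S\Vdash x:\tau_S$ | By the variable rule |

**Case:** $S=\lambda x{:}A.\,P$, so that $A_S=A\to A_P$.

| | |
|---|---:|
| $\tau_S=\sigma_x\to[\![A_P[\rho]]\!]_{(S,\,L,\,\mathsf{cod})}$ | By the arrow clause |
| $\quad=\sigma_x\to\tau_P$ | By Lemma 8 for (abs) |
| $\Delta_S,x{:}\sigma_x\Vdash P^-:\tau_P$ | By the induction hypothesis |
| $\Delta_S\Vdash S^-:\tau_S$ | By the abstraction rule |

**Case:** $S=P\,Q$, so that $A_P=A_Q\to A_S$. The name $u_Q$ does not occur in the log of $S$ or of any node above $S$. By Lemma 6 it is not free in $\Delta_S$, and it may serve as the fresh name in the arrow clause.

| | |
|---|---:|
| $\tau_P=(\forall u_Q.\,[\![A_Q[\rho]]\!]_{(P,\,L,\,\mathsf{dom}(\hat u_Q))})\to[\![A_S[\rho]]\!]_{(P,\,L,\,\mathsf{cod})}$ | By the arrow clause |
| $\quad=(\forall u_Q.\,\tau_Q)\to\tau_S$ | By Lemma 8 for (arg) and (fun) |
| $\Delta_S\Vdash P^-:\tau_P$ and $\Delta_S\Vdash Q^-:\tau_Q$ | By the induction hypothesis |
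| $\Delta_S\Vdash S^-:\tau_S$ | By the application rule |

**Case:** $S=\Lambda\alpha{:}\kappa.\,P$, so that $A_S=\forall\alpha{:}\kappa.\,A_P$. The environment $\rho_P$ extends $\rho$ by assigning $V_\kappa(S,L,\epsilon)$ to $\alpha$.

| | |
|---|---:|
| $\tau_S=[\![A_P[\rho_P]]\!]_{(S,\,L,\,\mathsf{all})}$ | By the quantifier clause |
| $\quad=\tau_P$ | By Lemma 8 for (gen) |

Since $S^-=P^-$ and $\Delta_S=\Delta_P$, the induction hypothesis is the required judgment.

**Case:** $S=P\,C$, so that $A_P=\forall\alpha{:}\kappa.\,B$ and $A_S=[C/\alpha]B$, with $C$ of kind $\kappa$.

| | |
|---|---:|
| $V_\kappa(P,L,\epsilon)=C[\rho]$ | Since $(P,L,\epsilon)$ is a site for $C$ |
| $\tau_P=[\![A_S[\rho]]\!]_{(P,\,L,\,\mathsf{all})}$ | By the quantifier clause |
| $\quad=\tau_S$ | By Lemma 8 for (inst) |

Again the induction hypothesis is the required judgment. □

**Theorem 10 (Collapse)** *For a pure $\lambda$-term $M$ the following are equivalent.*

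1. *$M$ is typable in $\mathbf F_\omega$.*
2. *$M$ has a shape.*
3. *$M$ is typable in $\mathbf F_1$.*

**Proof:** Assume (1), and record the derivation as an explicit term. Abstract its free term variables and then its free constructor variables, obtaining a closed well-typed term $E$. Theorem 9, applied to the node of the original term, gives (2). Lemma 2 shows that (2) implies (3). Finally, $\mathbf F_1$ is a subsystem of $\mathbf F_\omega$. □

Since $\mathbf 2\,\mathbf 2\,\mathbf K$ separates $\mathbf F_0$ from $\mathbf F_\omega$, the typability hierarchy has exactly two levels.

## 7 Positive Recursive Types

Problem 5 concerns simple types extended with $\mu\alpha.\,A$, where $\alpha$ occurs only positively in $A$. Two rules allow a term of type $\mu\alpha.\,A$ to be given the type $[\mu\alpha.\,A/\alpha]A$, and conversely.

By Theorem 10, to prove a term untypable in $\mathbf F_\omega$ we need only examine the three rules for shapes. We do so by following the rightmost branch. Define the *length* and *head* of a shape by

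$$
\begin{array}{ll}
\mathrm{len}(o)=0, & \mathrm{hd}(o)=o,\\
\mathrm{len}(q(\tau_1,\dots,\tau_m))=0, & \mathrm{hd}(q(\tau_1,\dots,\tau_m))=q,\\
\mathrm{len}(\sigma\to\tau)=1+\mathrm{len}(\tau),\quad & \mathrm{hd}(\sigma\to\tau)=\mathrm{hd}(\tau).
\end{array}
$$

**Lemma 11 (Length under Substitution)** *We have $\mathrm{len}(\tau\theta)\ge\mathrm{len}(\tau)$, with equality if $\theta$ does not move $\mathrm{hd}(\tau)$.*

**Proof:** By induction on $\mathrm{len}(\tau)$. □

The term below passes two functions to the same parameter $f$. One lengthens the rightmost branch of its argument's shape, and the other shortens it. Let $c,y,z$ be free variables, and put

$$
\begin{aligned}
N&=\lambda f.\ c\ (f\,(f\,y))\ (f\,(\lambda h.\,f\,y)),\\
M&=\bigl(\lambda x.\ c\ (x\,(\lambda g.\,\lambda h.\,g))\ (x\,(\lambda g.\,g\,z))\bigr)\ N.
\end{aligned}
$$

**Theorem 12 (Separation)** *The term $M$ is typable with positive recursive types, but not in $\mathbf F_\omega$.*

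**Proof:** Let $T=\mu\alpha.\,o\to\alpha$, and assume $c:T\to T\to T$, $y:T$ and $z:o$. Both $\lambda g.\,\lambda h.\,g$ and $\lambda g.\,g\,z$ have type $T\to T$. If $f:T\to T$, then $\lambda h.\,f\,y$ has type $o\to T$ and hence type $T$. Thus $N:(T\to T)\to T$ and $M:T$.

Suppose that $M$ is typable in $\mathbf F_\omega$. By Theorem 10 it has a shape. In that derivation $N$ has a shape $(\forall u.\,\varphi)\to\psi$. The scheme of $f$ is $\forall u.\,\varphi$, and the scheme of $x$ is $\forall t.\,(\forall u.\,\varphi)\to\psi$. The two uses of $x$ give substitutions $\theta_1,\theta_2$ acting on $t$ such that

$$\lambda g.\,\lambda h.\,g\ \text{ has shape }\ \varphi\theta_1,\qquad \lambda g.\,g\,z\ \text{ has shape }\ \varphi\theta_2 .$$

Here and below, bound names are chosen distinct and so as to avoid capture.

We first show that $\varphi$ is an arrow. Suppose it has length $0$. If its head belongs to $u$, then $\varphi\theta_1$ has length $0$, although it is the shape of an abstraction. Otherwise every occurrence of $f$ has a shape of length $0$, although $f$ is applied. So we may write $\varphi=(\forall v.\,\delta)\to\gamma$.

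In the derivation for $\lambda g.\,\lambda h.\,g$, the shape $\gamma\theta_1$ is an arrow whose codomain is an instance of $\delta\theta_1$. By Lemma 11,

$$\mathrm{len}(\gamma\theta_1)>\mathrm{len}(\delta).\tag{1}$$

In the derivation for $\lambda g.\,g\,z$, the occurrence of $g$ has shape $\delta\theta_2\theta'$, with $\theta'$ acting on $v$. This shape is an arrow with codomain $\gamma\theta_2$. Neither $\theta_2$ nor $\theta'$ moves a selector of $u$, so

$$\text{if }\mathrm{hd}(\delta)\text{ belongs to }u,\text{ then }\mathrm{len}(\delta)>\mathrm{len}(\gamma).\tag{2}$$

Finally, the four occurrences of $f$ in $N$ give substitutions $\iota_1,\dots,\iota_4$ acting on $u$ with

$$\mathrm{len}(\delta\iota_1)=\mathrm{len}(\gamma\iota_2),\qquad\mathrm{len}(\delta\iota_3)=1+\mathrm{len}(\gamma\iota_4).\tag{3}$$

**Case:** $\mathrm{hd}(\gamma)$ belongs to $u$.

| | |
|---|---:|
| $\mathrm{len}(\gamma)>\mathrm{len}(\delta)$ | By (1) and Lemma 11 |
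| $\mathrm{len}(\delta\iota_1)\ge\mathrm{len}(\gamma)>\mathrm{len}(\delta)$ | By (3) and Lemma 11 |
| $\mathrm{hd}(\delta)$ belongs to $u$ | By Lemma 11 |
| Contradiction | By (2) |

**Case:** $\mathrm{hd}(\gamma)$ does not belong to $u$.

| | |
|---|---:|
| $\mathrm{len}(\delta\iota_1)=\mathrm{len}(\gamma)$ and $\mathrm{len}(\delta\iota_3)=1+\mathrm{len}(\gamma)$ | By (3) and Lemma 11 |
| $\mathrm{hd}(\delta)$ belongs to $u$ | By Lemma 11, as these lengths differ |
| $\mathrm{len}(\delta)\le\mathrm{len}(\delta\iota_1)=\mathrm{len}(\gamma)$ | By Lemma 11 |
| Contradiction | By (2) |

□

## 8 Conclusions

We have shown that $\mathbf F_\omega$ and $\mathbf F_1$ type the same pure terms, and that some term typable with a single strictly positive recursive type lies outside both. Both results come from one characterization: a term is typable in $\mathbf F_\omega$ exactly when it can be typed with quantifiers that make finite choices among shapes already written in the type.

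The translation does not preserve types, and it depends on the whole program. The shape given to a function provides for the arguments it meets in that program and need not provide for any others. This is why the collapse is compatible with the strictness of the hierarchy of definable functions. The size of the shapes depends on the normalization of the explicit term, and we have made no attempt to control it.

Normalization alone does not suffice for the construction. The term of Theorem 12 is strongly normalizing, as are all terms typable with positive recursive types [Men91]. The proof of Lemma 6 also needs each type to have a finite normal form, and this fails once recursive types are unfolded. It would be interesting to know whether the two conditions are enough in general. In particular, we have not determined whether every strongly normalizing term typable in Girard's System U is typable in $\mathbf F_1$.
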